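\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{hypothesis}{Hypothesis}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\DD{\mathbb{D}}
\newcommand\TT{\mathbb{T}}
\newcommand\EE{\mathbb{E}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cG{\mathcal{G}}
\newcommand\cN{\mathcal{N}}
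\newcommand\cP{\mathcal{P}}
\newcommand\cV{\mathcal{V}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\bH{\mathbf{H}}
\newcommand\bY{\mathbf{Y}}
\newcommand\rh{\mathbf{h}}
\newcommand\E{\mathrm{e}}
\newcommand\I{\mathrm{i}}

\begin{document}

\title[Recurrent Quantum Graphs]{Spectral Types of Recurrent Quantum Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study quantum graphs with independent random edge lengths on an arbitrary infinite graph of bounded degree without vertices of degree two. We prove that a fractional moment of the Green's function decays exponentially in the effective resistance of the underlying discrete graph. As a consequence, there is almost surely no absolutely continuous spectrum if this graph is recurrent, and the spectrum is pure point if its volume growth is subquadratic. These statements hold at all energies for exponentially distributed lengths, and above an explicit threshold for lengths distributed uniformly in an interval. We also bound the mean Landauer conductance by a multiple of the classical conductance, and the localization length of a wire by a multiple of its cross-section. The spectral results extend to discrete Laplacians with an arbitrarily weak Cauchy potential.
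\end{abstract}

\maketitle
{\scriptsize\tableofcontents}

\section{Introduction}\label{sec:intro}

A quantum graph describes waves travelling along a network of one-dimensional wires (see \cite{bk}). When the network is infinite, one would like to read off from its geometry whether the waves can escape to infinity, that is, whether the Hamiltonian has absolutely continuous spectrum. Exner, Kostenko, Malamud and Neidhardt \cite{ekmn} showed that self-adjointness, semiboundedness and discreteness of the spectrum are governed by a weighted discrete Laplacian, even if edges may be arbitrarily short. This correspondence does not determine the spectral type. Deciding whether the Kirchhoff Laplacian has absolutely continuous spectrum is singled out as an open problem in \cite[\S 5.3.1]{ekmn}.

Apart from periodic and equilateral graphs, most known answers rest on a reduction to one dimension. This is the case for radial trees \cite{dfis,ess,hp} and for aperiodic chains \cite{bs,dfas}. On regular trees with independent random lengths, absolutely continuous spectrum survives weak disorder \cite{asw}. On multidimensional lattice graphs, localization has been proved near spectral edges \cite{ehs,kp}. The scaling theory \cite{aalr} predicts much more: with time reversal symmetry and without spin, disorder should destroy extended states at all energies in dimensions up to two. For the discrete Anderson model on $\Z^2$ with uniformly distributed potential, pure point spectrum is obtained in the recent preprint \cite{oai2} (see \cite{oai3} for absolutely continuous spectrum on $\Z^d$, $d\ge3$, and \cite{swz} for edge localization on more general discrete graphs). Our aim is to prove a version of this prediction that requires no lattice structure, planarity or symmetry of the graph. The role of ``dimension at most two'' is played by recurrence.

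Let us describe the setting. Let $\cG_d=(\cV,\cE)$ be a discrete graph, let $\cE_v$ be the set of edges at $v$, and let $\cG$ be the metric graph in which the edge $e$ has length $|e|$.

\begin{hypothesis}\label{hyp:graph}
$\cG_d$ is infinite, connected and simple. All degrees are at most $\Delta<\infty$, and no vertex has degree two.
\end{hypothesis}

\begin{hypothesis}\label{hyp:length}
The lengths $|e|>0$ are independent and have a common lower semicontinuous density $\rho$, which is positive on an open interval of length $L\in(0,\infty]$. We set $k_0:=2\pi/L$.
\end{hypothesis}

For instance, $k_0=0$ for the exponential distribution (in which case $\inf|e|=0$ almost surely), and $k_0=2\pi/(b-a)$ for the uniform distribution on $(a,b)$. Fix a nonrandom function $\alpha\colon\cV\to[0,\infty)$. The Hamiltonian $\bH_\alpha$ acts in $L^2(\cG)$ as $-f''$ on each edge, subject to
\begin{equation}\label{eq:bc}
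f\ \text{is continuous at}\ v,\qquad \sum_{e\in\cE_v}f_e'(v)=\alpha(v)f(v),\qquad v\in\cV,
\end{equation}
where derivatives point away from $v$. Thus $\bH_0$ is the Kirchhoff Laplacian. The operator $\bH_\alpha$ is almost surely self-adjoint. We write $G(x,y;k)$ for the kernel of $(\bH_\alpha-k^2)^{-1}$ when $\im k>0$, and for its boundary value when $k>0$ (see Appendix \ref{app}).

The geometry enters only through the discrete graph with unit conductances. Put $\cD(u):=\sum_{\{v,v'\}\in\cE}|u(v)-u(v')|^2$. For $x\in\cV$ and a finite set $Q\subset\cV\setminus\{x\}$, define
\begin{equation}\label{eq:R}
R(x,Q):=\sup_u \frac1{\cD(u)},
\end{equation}
where $u\colon\cV\to[0,1]$ vanishes at $x$ and equals $1$ on $Q$ and outside a finite set. Let $R(x,y):=R(x,\{y\})$ and $R(x,x):=0$. The simple random walk on $\cG_d$ is recurrent exactly when $R(x,\emptyset)=\infty$, and then $R(x,y)$ is the usual effective resistance (see \cite[Chapters 2 and 9]{lp}).

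\begin{theorem}\label{th:main}
Assume Hypotheses \ref{hyp:graph} and \ref{hyp:length}.
\begin{itemize}
\item[(i)] If $\cG_d$ is recurrent, then almost surely $\sigma_{\rm ac}(\bH_\alpha)\cap(k_0^2,\infty)=\emptyset$.
\end{itemize}
Suppose also that $\sup_\ell\,(1+\ell)^2\rho(\ell)<\infty$. Then:
\begin{itemize}
\item[(ii)] For almost every $k>k_0$ there are $c,C>0$, depending only on $\Delta$, $\rho$ and $k$, such that
\begin{equation}\label{eq:main}
\EE\,|G(x,y;k)|^{1/8}\le C\,\E^{-cR(x,y)},\qquad x,y\in\cV.
\end{equation}
\item[(iii)] If $\sum_{y\in\cV}\E^{-cR(x,y)}<\infty$ for all $x\in\cV$ and $c>0$, then almost surely the spectrum of $\bH_\alpha$ in $(k_0^2,\infty)$ is pure point.
\end{itemize}
\end{theorem}

Part (i) covers the square, hexagonal and triangular lattices and the Penrose rhombus tilings. We are not aware of an earlier result of this kind even for the square lattice quantum graph. Part (iii) covers every graph whose balls of radius $n$ contain $o(n^2)$ vertices (Corollary \ref{cor:growth}). Part (ii) shows that the localization length of a wire is at most proportional to its cross-section (Example \ref{ex:wire}). This is the order predicted by Thouless \cite{tho}; compare the much weaker bound of \cite{bou} for discrete strips. The method also gives an upper Ohm's law in every dimension (Theorem \ref{th:ohm}), and it applies at all energies to discrete Laplacians with Cauchy potentials (Theorem \ref{th:lloyd}).

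Two questions are not settled here. On the square lattice we obtain singular spectrum and power-law decay in \eqref{eq:main}, but not the pure point spectrum which \cite{oai2} gives for the discrete model with uniform potential. Also, if $L<\infty$, we prove nothing below $k_0^2$. No result of \cite{oai2,oai3} is used.

The idea of the proof is as follows. We attach a lead at a vertex and consider its reflection coefficient $F$. For $k>k_0$ most phases $\E^{\I k|e|}$ contain independent factors distributed according to a Poisson kernel. Averaging over such a factor amounts to inserting an absorber, so $F$ becomes an explicit bounded martingale when the factors are revealed one vertex at a time. By reciprocity, a vertex reached with intensity $m$ contributes at least a multiple of $m^2$ to the variance of $F$. The intensities are therefore square summable. On the other hand, their sum over a cutset bounds the escaping flux $1-|F|^2$. On a recurrent graph these two facts force the flux to vanish.

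Several ingredients are classical. Averaging by analyticity goes back to Lloyd \cite{llo} and, for scattering matrices, to \cite{mps}. Following the transmission while layers are added is the idea behind the DMPK equation \cite{dor,mpk}. The summation over cutsets is an extremal length argument \cite{duf}. Fractional moments were introduced in \cite{am}, and the passage to point spectrum follows Simon and Wolff \cite{sw}. Power-law bounds in two dimensions were obtained by other means for the vertex-reinforced jump process in \cite{kop,sab}.

The paper is arranged as follows. Section \ref{sec:net} contains the two main estimates, stated for finite scattering networks. In Section \ref{sec:random} we apply them to metric graphs with random lengths. Theorem \ref{th:main} is proved in Section \ref{sec:spec}, and Section \ref{sec:discrete} treats discrete Laplacians. Appendix \ref{app} records the facts on Green's functions and leads that we use.

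\subsection*{Notation}
$\DD$ is the open unit disc, and $\TT$ is the unit circle with normalized Lebesgue measure. The Poisson density on $\TT$ is $P_r(z)=(1-r^2)|z-r|^{-2}$. For a matrix $A$, we denote by $A^\top$ its transpose, by $\|A\|$ its operator norm and by $\|A\|_2$ its Hilbert--Schmidt norm. A matrix is \emph{symmetric} if $A=A^\top$. For a random matrix, $\Var A:=\EE\|A-\EE A\|_2^2$.

\section{Random scattering networks}\label{sec:net}

\subsection{Reflection matrices}

We use the scattering description of graphs (cf. \cite{kosch,ks}). Consider a finite graph with degrees at most $\Delta$, in which $N\ge1$ vertices carry one \emph{lead} each. The half-edges and the leads are called \emph{ports}, and $\cP$ is the set of all ports. Let $\iota\colon\C^N\to\C^\cP$ be the inclusion of the lead coordinates, and let $\pi_v$ be the restriction to the ports at $v$.

Given $w_e\in\TT$ for each edge, define a symmetric matrix $W$ on $\C^\cP$ by $(W\eta)_i=w_e\eta_{i'}$ if $i,i'$ are the two halves of $e$, and $(W\eta)_i=0$ if $i$ is a lead. A \emph{network} consists of these data and a symmetric contraction $Y$ on $\C^\cP$. For an input $a\in\C^N$, the incoming and outgoing amplitudes $\xi$ and $\eta$ satisfy
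\begin{equation}\label{eq:net}
\xi=W\eta+\iota a,\qquad \eta=Y\xi.
\end{equation}
For $0<\tau<1$ set
\[
\Xi_\tau:=(1-\tau WY)^{-1}\iota,\qquad F_\tau:=\iota^\top Y\,\Xi_\tau.
\]
If $\xi=\tau W\eta+\iota a$, then
\begin{equation}\label{eq:energy}
\|\xi\|^2=\|a\|^2+\tau^2\big(\|\eta\|^2-\|\iota^\top\eta\|^2\big),
\end{equation}
and hence $\|F_\tau\|\le1$. The fixed vectors of the contraction $WY$ form a reducing subspace. It is contained in $\ran W$ and so is orthogonal to $\ran\iota$. Therefore the limits $\Xi$ and $F$ of $\Xi_\tau$ and $F_\tau$ as $\tau\uparrow1$ always exist, and $\xi=\Xi a$ solves \eqref{eq:net}. We call $F$ the \emph{reflection matrix}.

We say that $Y$ \emph{splits at} $v$ if it is the direct sum of a block $Y_v$ on the ports at $v$ and a block on the other ports. If moreover $Y_v$ is unitary, then $Y$ is \emph{lossless at} $v$.

\begin{lemma}\label{lem:vertex}
Let $Y$ split at $v$. Let $Y^0$ be obtained by replacing $Y_v$ with $0$, let $\Xi^0_\tau$ and $F^0_\tau$ correspond to $Y^0$, and put $t_\tau:=\pi_v\Xi_\tau^0$. Then $\|t_\tau\|\le1$, and there is a symmetric matrix $B$ with $\|B\|\le\tau$, independent of $Y_v$, such that
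\begin{equation}\label{eq:vertex}
\pi_v\Xi_\tau=(1-BY_v)^{-1}t_\tau,\qquad
F_\tau=F_\tau^0+t_\tau^\top Y_v(1-BY_v)^{-1}t_\tau.
\end{equation}
\end{lemma}

\begin{proof}
Put $T:=(1-\tau WY^0)^{-1}$ and $B:=\tau\pi_vTW\pi_v^\top$. The Neumann series shows that $B$ is symmetric. For a vector $b$ on the ports at $v$, the system
\[
\xi=\tau W\eta+\iota a,\qquad \eta=Y^0\xi+\pi_v^\top b
\]
has the unique solution $\xi=T(\iota a+\tau W\pi_v^\top b)$. Since $1+\tau Y^0TW=T^\top$, we get
\[
\pi_v\xi=t_\tau a+Bb,\qquad \iota^\top\eta=F^0_\tau a+t_\tau^\top b.
\]
Moreover, $\|\eta\|^2\le\|\xi\|^2-\|\pi_v\xi\|^2+\|b\|^2$. Together with \eqref{eq:energy} this gives $\|\pi_v\xi\|^2\le\|a\|^2+\tau^2\|b\|^2$, which proves both norm bounds. The original network corresponds to $b=Y_v\pi_v\xi$, and \eqref{eq:vertex} follows.
\end{proof}

We call $t:=\lim_{\tau\uparrow1}t_\tau$ the \emph{incident wave} at $v$. The appearance of the same matrix on both sides of $Y_v(1-BY_v)^{-1}$ in \eqref{eq:vertex} expresses reciprocity.

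\subsection{Noisy vertices}

\begin{definition}\label{def:noisy}
Let $\bY$ be a bounded analytic function on $\DD^d$ with values in symmetric matrices and with unitary boundary values. Let $\zeta$ be uniformly distributed on $\TT^d$ and let $0<\delta<1$. The random matrix $\bY(\zeta)$ is \emph{$\delta$-noisy} if
\begin{itemize}
\item[(a)] $\|\bY(0)\|\le1-\delta$;
\item[(b)] $\Var\big(t^\top\bY(\zeta)(1-B\bY(\zeta))^{-1}t\big)\ge\delta\|t\|_2^4$ for all matrices $t$ and all symmetric $B$ of matching size with $\|B\|<1$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:noisy}
Let $S$ be a symmetric unitary matrix of order $d\le\Delta$ with $|S_{ii}|\ge1/3$ for all $i$. Let $Z={\rm diag}(z_1,\dots,z_d)$, where the $z_i$ are independent with density $P_r$, $0<r<1$. Then $ZSZ$ is $\delta$-noisy with $\delta$ depending only on $r$ and $\Delta$.
\end{lemma}

\begin{proof}
We may write $z_i=(r+\zeta_i)/(1+r\zeta_i)$. Then $\bY(0)=r^2S$, which gives (a). Consider $A(z):=t^\top ZSZ(1-BZSZ)^{-1}t$ as a power series in $z\in\DD^d$. The coefficient of $z_i^2$ is $S_{ii}\,t_i^\top t_i$, where $t_i$ is the $i$-th row of $t$. Since $P_r\ge\varkappa:=\frac{1-r}{1+r}$, Parseval's identity yields
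\[
\Var A\ge\varkappa^{d}\int_{\TT^d}\|A(z)-\EE A\|_2^2\,dz
\ge\frac{\varkappa^\Delta}{9}\sum_i\|t_i\|^4\ge\frac{\varkappa^\Delta}{9\Delta}\|t\|_2^4.\qedhere
\]
\end{proof}

A vertex with a noisy block $\bY(\zeta)$ is said to be \emph{averaged} if this block is replaced by $\bY(0)$. Fix all other blocks. Then $F_\tau$, and the matrix $t_\tau$ at any other vertex, are analytic in $\zeta$ and bounded uniformly in $\tau$. The mean value theorem and bounded convergence give the following rule.
\begin{itemize}
\item[(M)] \emph{Taking the expectation of $F$ over a noisy block is the same as averaging its vertex. This also holds for the incident wave at any other vertex and, if $N=1$, for $h(F)$ with $h$ analytic near $\overline\DD$.}
\end{itemize}

\subsection{The flux estimate}

\begin{hypothesis}\label{hyp:net}
$u$ is a function on the vertices with values in $[0,1]$, which vanishes at all vertices carrying a lead. The matrix $Y$ is lossless at every vertex where $u<1$. For a subset $\cN$ of $U:=\{0<u<1\}$, the blocks $Y_v$, $v\in\cN$, are independent and $\delta$-noisy. All other data are nonrandom.
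\end{hypothesis}

Say that $v'$ is \emph{visible} from $v$ if there is a walk from $v$ to $v'$ all of whose interior vertices lie in $U\setminus\cN$. In particular, $v$ and its neighbours are visible from $v$. Let $u_-(v)$ and $u_+(v)$ be the minimum and the maximum of $u$ over the vertices visible from $v$, and set
\[
\lambda(v):=u_+(v)-u_-(v),\qquad \Lambda(u):=\sum_v\lambda(v)^2.
\]

\begin{theorem}\label{th:flux}
Under Hypothesis \ref{hyp:net},
\[
\EE\tr(1-F^*F)\le C_0\,\Lambda(u),\qquad C_0:=36\,\delta^{-5}+18(\Delta+1).
\]
\end{theorem}

\begin{proof}
(i) \emph{The martingale.} Enumerate $\cN=\{v_1,\dots,v_J\}$ so that $u_+(v_i)$ is nondecreasing. For $0\le j\le J$, let the $j$-th network be the one in which $v_{j+1},\dots,v_J$ are averaged. Denote its matrices by $F_j$ and $\Xi_j$, and its incident wave at $v_i$, $i>j$, by $t_{i,j}$. Put
\[
g_j:=N-\EE\|F_j\|_2^2,\qquad m_i:=\EE\|t_{i,i-1}\|_2^2.
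\]
We have to estimate $g_J$.

By (M), $(F_j)$ is a martingale for the filtration generated by $Y_{v_1},Y_{v_2},\dots$. Apply \eqref{eq:vertex} and Definition \ref{def:noisy}(b) at $v_i$, and let $\tau\uparrow1$. This shows that the conditional variance of $F_i$ given the first $i-1$ blocks is at least $\delta\|t_{i,i-1}\|_2^4$. By Jensen's inequality,
\begin{equation}\label{eq:gain}
g_{i-1}-g_i\ge\delta m_i^2.
\end{equation}
Again by (M), $t_{i,j}$ is the conditional expectation of $t_{i,i-1}$ given the first $j$ blocks. Hence \eqref{eq:vertex} and Definition \ref{def:noisy}(a) give
\begin{equation}\label{eq:intensity}
\EE\|\pi_{v_i}\Xi_j\|_2^2\le\delta^{-2}\,\EE\|t_{i,j}\|_2^2\le\delta^{-2}m_i,\qquad j<i.
\end{equation}

(ii) \emph{Cutsets.} Call $v$ \emph{wide} if $\lambda(v)\ge1/3$. The number $n$ of ports at wide vertices is at most $9(\Delta+1)\Lambda(u)$. For $s\in[1/3,2/3]$ put
\[
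\Omega:=\{v\colon u_+(v)\le s\},\qquad I(s):=\{i\colon u_-(v_i)\le s<u_+(v_i)\},
\]
and let $j=j(s)$ be the number of vertices in $\cN\cap\Omega$. Thus $i>j$ for all $i\in I(s)$, and the $j$-th network is lossless at every vertex of $\Omega$.

A vertex outside $\Omega$ which carries a lead has $u_-=0$ and $u_+>s$, so it is wide. Next, let $v'\notin\Omega$ be a neighbour of some $v\in\Omega$, and suppose that $v'$ is not wide. We have $u_-(v')\le u(v)\le s<u_+(v')$, and therefore $v'\in U$. If $v'$ were not in $\cN$, every vertex visible from $v'$ would be visible from $v$, so that $u_+(v')\le u_+(v)\le s$. Hence $v'=v_i$ with $i\in I(s)$.

Let $\xi=\Xi_ja$ and $\eta$ be the amplitudes in the $j$-th network. The inputs $a$ for which $\xi$ vanishes at all ports of wide vertices form a subspace of codimension at most $n$. Such an input is supported on leads attached to $\Omega$. The sum of $|\xi_p|^2-|\eta_p|^2$ over the ports $p$ at $\Omega$ is zero, and the two halves of an edge inside $\Omega$ cancel in this sum. Thus $\|a\|^2-\|F_ja\|^2$ is at most the sum of $|\eta_p|^2$ over the half-edges leaving $\Omega$. These amplitudes arrive at neighbours of $\Omega$, and so
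\[
\|a\|^2-\|F_ja\|^2\le\sum_{i\in I(s)}\|\pi_{v_i}\Xi_ja\|^2.
\]
Since $0\le1-F_j^*F_j\le1$, taking traces and using \eqref{eq:intensity} we obtain
\begin{equation}\label{eq:cut}
g_{j(s)}\le n+\delta^{-2}\sum_{i\in I(s)}m_i.
\end{equation}

(iii) \emph{Summation.} If $g_J\le2n$, we are done, so assume $g_J>2n$. The sequence $(g_j)$ is nonincreasing. Hence $n<g_{j(s)}/2$, and $g_{i-1}\le g_{j(s)}$ for $i\in I(s)$. Now \eqref{eq:cut} gives
\[
\frac{\delta^2}2\le\sum_{i\in I(s)}\frac{m_i}{g_{i-1}}.
\]
Integrate over $s\in[1/3,2/3]$, and use the Cauchy--Schwarz inequality and \eqref{eq:gain}:
\[
\frac{\delta^4}{36}\le\Big(\sum_i\lambda(v_i)\frac{m_i}{g_{i-1}}\Big)^2
\le\frac{\Lambda(u)}\delta\sum_i\frac{g_{i-1}-g_i}{g_{i-1}g_i}\le\frac{\Lambda(u)}{\delta\,g_J}.\qedhere
\]
\end{proof}

\subsection{Exponential decay}

With a single lead, Theorem \ref{th:flux} can be iterated. Call functions $u_0,\dots,u_{\nu-1}$ with values in $[0,1]$ \emph{nested} if $u_{j+1}=0$ wherever $u_j<1$. The sets $U_j:=\{0<u_j<1\}$ are then disjoint.

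\begin{theorem}\label{th:iter}
Let the network have a single lead, attached at $x$, and let $u_0,\dots,u_{\nu-1}$ be nested functions vanishing at $x$. Suppose that $Y$ is lossless wherever $u_{\nu-1}<1$, that the blocks at the vertices of some sets $\cN_j\subset U_j$ are independent and $\delta$-noisy, and that all other data are nonrandom. Then
\[
\EE\,(1-|F|^2)^{1/8}\le\prod_{j=0}^{\nu-1}\big(4C_0\Lambda(u_j)\big)^{1/8},
\]
where $\Lambda(u_j)$ is defined by means of $\cN_j$.
\end{theorem}

\begin{proof}
We first observe that M\"obius transformations of $F$ can be realized at $x$. Let $\theta\in\DD$ and $\omega:=(1-|\theta|^2)^{1/2}$. Replace the incoming and outgoing amplitudes $a,b$ on the lead by $(a-\bar\theta b)/\omega$ and $(b-\theta a)/\omega$. This turns $F$ into $(F-\theta)/(1-\bar\theta F)$. With the lead listed first, it transforms the block $Y_x$ according to
\[
\begin{pmatrix}s&q^\top\\ q&Y'\end{pmatrix}\longmapsto
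\frac1{1-\bar\theta s}\begin{pmatrix}s-\theta&\omega q^\top\\ \omega q&(1-\bar\theta s)Y'+\bar\theta qq^\top\end{pmatrix}.
\]
The new block is symmetric. It is unitary because $|a|^2-|b|^2$ is preserved.

Let $\Phi_j$ be the reflection coefficient when the vertices of $\cN_j,\dots,\cN_{\nu-1}$ are averaged, so that $\Phi_\nu=F$. Fix the blocks in $\cN_0,\dots,\cN_{j-1}$, and let $\EE_j$ be the expectation over those in $\cN_j$. By (M), $\EE_j\Phi_{j+1}=\Phi_j$. It suffices to show that
\begin{equation}\label{eq:step}
\EE_j(1-|\Phi_{j+1}|^2)^{1/8}\le\big(4C_0\Lambda(u_j)\big)^{1/8}(1-|\Phi_j|^2)^{1/8}.
\end{equation}
If $|\Phi_j|=1$, both sides vanish. Otherwise put $\theta:=\Phi_j$ and $\Psi:=(\Phi_{j+1}-\theta)/(1-\bar\theta\Phi_{j+1})$. The averaged vertices in the definition of $\Phi_{j+1}$ lie in $\{u_j=1\}$. Hence $\Psi$ is the reflection coefficient of a network satisfying Hypothesis \ref{hyp:net} with $u_j$ and $\cN_j$, and
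\[
\EE_j(1-|\Psi|^2)\le C_0\Lambda(u_j).
\]
The variable $(1+\bar\theta\Psi)^{-1/2}$ has argument in $[-\pi/4,\pi/4]$, and it has mean $1$ by (M). Therefore $\EE_j|1+\bar\theta\Psi|^{-1/2}\le\sqrt2$. Since
\[
1-|\Phi_{j+1}|^2=(1-|\theta|^2)\,\frac{1-|\Psi|^2}{|1+\bar\theta\Psi|^2},
\]
the Cauchy--Schwarz and Jensen inequalities give \eqref{eq:step}.
\end{proof}

Suitable nested functions are obtained by slicing an electric potential.

\begin{lemma}\label{lem:slice}
In a finite connected graph, let $R$ be the effective resistance between $x$ and a nonempty set $\cB\not\ni x$. Let $K\ge2$ and $\nu:=\lfloor R/(2K)\rfloor$. There are nested functions $u_0,\dots,u_{\nu-1}$ with $u_j(x)=0$, $u_j|_\cB=1$ and $\cD(u_j)\le1/K$, such that no edge meets two different sets $U_j$.
\end{lemma}

\begin{proof}
Let $\varphi$ be the potential of the unit current, with $\varphi(x)=0$ and $\varphi|_\cB=R$. Let $I_e$ be the interval between the values of $\varphi$ at the ends of $e$. Conservation of current gives $\sum_{e\colon s\in I_e}|I_e|=1$ for almost every $s\in(0,R)$. In particular, $|I_e|\le1$. Put
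\[
J_j:=[2jK,(2j+1)K],\qquad u_j:=\min\{1,\max\{0,\varphi/K-2j\}\}.
\]
Then $\cD(u_j)\le K^{-2}\sum_e|I_e|\,|I_e\cap J_j|=1/K$. The other claims hold because the intervals $J_j$ are separated by gaps of length $K>1$.
\end{proof}

\section{Quantum graphs with random edge lengths}\label{sec:random}

Throughout this section Hypothesis \ref{hyp:length} is assumed, $k>k_0$, and $\varepsilon:=1/(4\Delta^4)$.

\subsection{Decomposition of the phases}\label{ss:dec}

The phase $\E^{\I k|e|}$ has the density
\[
\rho_k(\E^{\I\vartheta})=\frac{2\pi}k\sum_{n\in\Z}\rho\Big(\frac{\vartheta+2\pi n}k\Big).
\]
It is lower semicontinuous, and it is strictly positive because $kL>2\pi$.

\begin{lemma}\label{lem:dec}
There are $r\in(0,1)$ and a probability density $\chi$ on $\TT$ such that $\rho_k\ge(1-\varepsilon)\,\chi*P_{r^2}$.
\end{lemma}

\begin{proof}
The function $\rho_k$ is an increasing limit of positive continuous functions. Choose one of them, $\psi$, with $\int\psi\ge1-\varepsilon/2$. Since $\psi*P_{r^2}\to\psi$ uniformly as $r\uparrow1$, we have $(1-\varepsilon/2)\,\psi*P_{r^2}\le\psi$ for some $r$. Take $\chi:=\psi/\int\psi$.
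\end{proof}

As $P_{r^2}=P_r*P_r$, the phases can be generated as follows. \emph{Mark} the edges independently with probability $1-\varepsilon$. On a marked edge with halves $i,i'$, the phase is a product $w'_ez_iz_{i'}$ of independent variables with densities $\chi$, $P_r$ and $P_r$. On an unmarked edge it has the density $\varepsilon^{-1}(\rho_k-(1-\varepsilon)\chi*P_{r^2})$.

Consider a network with $w_e=\E^{\I k|e|}$ and a set $U$ of vertices which carry no lead and do not have degree two. Suppose that the block at $v\in U$ is the scattering matrix of \eqref{eq:bc},
\begin{equation}\label{eq:Sv}
(S_v)_{ij}=\frac2{d+\I\alpha(v)/k}-\delta_{ij},
\end{equation}
where $d$ is the number of ports at $v$. Its diagonal entries have modulus $1$ if $d=1$, and at least $1-2/d\ge1/3$ if $d\ge3$. Let $\cN$ be the set of vertices in $U$ all of whose edges are marked. Let $Z$ be the diagonal matrix with entries $z_i$ on the ports at $\cN$ and $1$ elsewhere, and write $W=ZW'Z$. Since $Z\iota=\iota$, the pairs $(W,Y)$ and $(W',ZYZ)$ have the same reflection matrix. By Lemma \ref{lem:noisy} we conclude:
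\begin{itemize}
\item[(N)] \emph{Conditionally on the marks and on all variables except the $z_i$ at $\cN$, the matrix $F$ is the reflection matrix of a network with independent $\delta$-noisy blocks at $\cN$. Here $\delta$ depends only on $\Delta$, $\rho$ and $k$.}
\end{itemize}

\begin{lemma}\label{lem:perc}
Let $U=\{0<u<1\}$ and let $\cN$ be as above. Then $\Lambda(u)$ depends only on the marks of the edges meeting $U$, and $\EE\,\Lambda(u)\le96\,\cD(u)$.
\end{lemma}

\begin{proof}
The first claim is clear. Call a self-avoiding path \emph{open} if its interior vertices lie in $U\setminus\cN$. In an open path of length $n$, each of the $n-1$ interior vertices has an unmarked edge. These edges can be selected in at most $\Delta^{n-1}$ ways, and each selection contains at least $(n-1)/2$ distinct edges. So a given path is open with probability at most $(\Delta\sqrt\varepsilon)^{n-1}$.

Every vertex $v'\ne v$ visible from $v$ is the end of an open path starting at $v$. Hence
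\[
\lambda(v)^2\le4\sum_{\gamma}|\gamma|\sum_{\{y,y'\}\in\gamma}|u(y)-u(y')|^2,
\]
where $\gamma$ runs over these paths and $|\gamma|$ is the number of edges in $\gamma$. An edge belongs to at most $2n\Delta^{n-1}$ oriented paths of length $n$. Since $\Delta^2\sqrt\varepsilon=1/2$, we get $\EE\,\Lambda(u)\le8\,\cD(u)\sum_{n\ge1}n^22^{1-n}=96\,\cD(u)$.
\end{proof}

\subsection{Ohm's law}

Take a finite graph with degrees at most $\Delta$, and disjoint nonempty sets of vertices $\cA,\cB$ such that no vertex outside $\cA\cup\cB$ has degree two. Attach a half-line to each vertex of $\cA\cup\cB$ and impose \eqref{eq:bc}. Let $\Sigma(k)$ be the unitary scattering matrix of the resulting metric graph. Its \emph{Landauer conductance} is $g(k):=\sum_{a\in\cA,\,b\in\cB}|\Sigma_{ba}(k)|^2$.

\begin{theorem}\label{th:ohm}
For every $k>k_0$ there is $C=C(\Delta,\rho,k)$ such that
\[
\EE\,g(k)\le C\min\{\cD(u)\colon u|_\cA=0,\ u|_\cB=1\}.
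\]
In particular, the mean conductance between opposite faces of a cube of side $n$ in $\Z^d$, $d\ge2$, is $O(n^{d-2})$.
\end{theorem}

\begin{proof}
The minimizer $u$ takes values in $[0,1]$. Form the network with leads at $\cA$ and blocks \eqref{eq:Sv}, deleting the rows and columns of the half-lines at $\cB$. It is lossless outside $\cB$, and $g(k)=\tr(1-F^*F)$ by unitarity of $\Sigma(k)$. Apply (N), Theorem \ref{th:flux} and Lemma \ref{lem:perc}. For the cube, take $u$ linear.
\end{proof}

\subsection{The escaping flux}

We return to an infinite graph satisfying Hypothesis \ref{hyp:graph}. Attach half-lines at $x$ and at the vertices of a finite set $Q\not\ni x$. Let $F_x^Q(k)$ be the reflection coefficient of the half-line at $x$, see \eqref{eq:F}.

\begin{theorem}\label{th:escape}
For almost every $k>k_0$ there is $c=c(\Delta,\rho,k)>0$ such that for all $x$ and $Q$
\begin{equation}\label{eq:escape}
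\EE\,\big(1-|F_x^Q(k)|^2\big)^{1/8}\le\E^{1-cR(x,Q)}.
\end{equation}
\end{theorem}

\begin{proof}
Let $X\ni x$ be a finite connected set disjoint from $Q$, and let $\partial X$ be the set of its neighbours outside $X$. Apply Lemma \ref{lem:glue} to the edges meeting $X$. It represents $F_x^Q(k)$ as the reflection coefficient of a network on $X\cup\partial X$ with one lead. Its matrix $Y$ has the unitary blocks \eqref{eq:Sv} at the vertices of $X$. It is independent of the lengths of the edges meeting $X$, so we may regard it as fixed.

Let $R_X$ be the effective resistance between $x$ and $\partial X$. Take the functions $u_j$ from Lemma \ref{lem:slice} with $K:=384\,\E^8C_0$. Use (N) with $U=\bigcup_jU_j$, and apply Theorem \ref{th:iter} conditionally. By Lemmas \ref{lem:slice} and \ref{lem:perc}, the variables $\Lambda(u_j)$ are independent and have means at most $96/K$. Hence
\[
\EE\,(1-|F^Q_x(k)|^2)^{1/8}\le(384\,C_0/K)^{\nu/8}=\E^{-\nu}\le\E^{1-R_X/(2K)}.
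\]
Finally, $\sup_XR_X=R(x,Q)$ by \eqref{eq:R}.
\end{proof}

\section{Spectral types}\label{sec:spec}

Let $\mu_x$ be the measure defined by $G(x,x;k)=\int(E-k^2)^{-1}d\mu_x(E)$. By Lemma \ref{lem:cyclic}, it suffices to study these measures.

\subsection{Absence of absolutely continuous spectrum}

\begin{proof}[Proof of Theorem \ref{th:main}(i)]
Recurrence means that $R(x,\emptyset)=\infty$. By Theorem \ref{th:escape} and Fubini's theorem, almost surely $|F_x^\emptyset(k)|=1$ for all $x$ and almost all $k>k_0$. By \eqref{eq:F},
\[
1-|F_x^\emptyset(k)|^2=\frac{4k\im G(x,x;k)}{|1-\I kG(x,x;k)|^2}.
\]
Thus $\im G(x,x;k)=0$ for almost all $k>k_0$, and $\mu_x$ is singular on $(k_0^2,\infty)$.
\end{proof}

\subsection{Decay of the Green's function}

Let $G^Q$ be the Green's function of the graph with half-lines attached at $Q$.

\begin{lemma}\label{lem:wegner}
Let $x\notin Q$ and $e\in\cE_x$, and fix all lengths except $|e|$. For $\im k>0$,
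\[
-\I kG^Q(x,x;k)=p(\E^{\I k|e|}),
\]
where $p$ is analytic on $\DD$, does not depend on $|e|$, and satisfies $\re p\ge0$ and $|p(0)|\le1$. For almost every $k>0$, the same holds almost surely for the boundary values.
\end{lemma}

\begin{proof}
Lemma \ref{lem:glue} for the single edge $e$ gives $F^Q_x(k)=f(\E^{\I k|e|})$, where $f$ is rational and $|f|\le1$ on $\DD$. Put $p:=(1+f)/(1-f)$. By \eqref{eq:F}, it only remains to bound $p(0)$. The value $f(0)$ is the reflection coefficient for the graph in which $e$ is replaced by two half-lines. So $p(0)=-\I k\widetilde G(x,x;k)$, where $\widetilde G$ is the Green's function of a graph which already has a half-line at $x$. By \eqref{eq:Sigma}, $|2p(0)-1|\le1$. Hence $|p(0)|\le1$ and $|1-f(0)|\ge1$. Both bounds persist as $\im k\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}(ii)]
The additional assumption on $\rho$ makes $\rho_k$ bounded. Since $|p|^{1/2}\le\sqrt2\re p^{1/2}$, Lemma \ref{lem:wegner} and the mean value theorem give
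\begin{equation}\label{eq:apriori}
\EE\,|kG^Q(x,x;k)|^{1/2}\le\sqrt2\,\|\rho_k\|_\infty.
\end{equation}
This settles the case $x=y$. For $x\neq y$, the matrix \eqref{eq:Sigma} is a contraction, so that $|2kG^{\{x,y\}}(x,y;k)|^2\le1-|F_x^{\{y\}}(k)|^2$. Applying \eqref{eq:rankone} twice, we get
\[
|2kG(x,y;k)|\le\big(1-|F_x^{\{y\}}(k)|^2\big)^{1/2}\,\big(1+|kG(y,y;k)|\big)\,\big(1+|kG^{\{y\}}(x,x;k)|\big).
\]
Raise this to the power $1/8$ and use H\"older's inequality with exponents $2,4,4$. Then \eqref{eq:escape} and \eqref{eq:apriori} yield \eqref{eq:main}.
\end{proof}

\subsection{Pure point spectrum}

\begin{proof}[Proof of Theorem \ref{th:main}(iii)]
A solution of $-f''=k^2f$ on $e=\{v,v'\}$ satisfies
\[
\|f\|_{L^2(e)}\le\frac{|e|^{1/2}}{|\sin k|e||}\big(|f(v)|+|f(v')|\big),\qquad k>0.
\]
The fraction has a finite moment of order $1/8$. By \eqref{eq:main} and the Cauchy--Schwarz inequality, $\EE\sum_e\|G(\cdot,x;k)\|_{L^2(e)}^{1/16}<\infty$ for almost every $k>k_0$. Hence almost surely
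\begin{equation}\label{eq:L2}
G(\cdot,x;k)\in L^2(\cG)\quad\text{for all $x\in\cV$ and almost all $k>k_0$}.
\end{equation}

Fix $x$ and an edge $e=\{x,x'\}$. For almost every choice of the other lengths, there is a value $|e|=\ell_0$ for which \eqref{eq:L2} holds whenever $k^2$ lies outside a Lebesgue null set $\cZ$. Fix such a choice and let $|e|=\ell$ vary. Note that $\cZ$ does not depend on $\ell$. Let $\Gamma_\ell(k)$ be the $2\times2$ matrix of values of the Green's function on $\{x,x'\}$, and put
\[
M_\ell(k):=\frac k{\sin k\ell}\begin{pmatrix}\cos k\ell&-1\\-1&\cos k\ell\end{pmatrix},\qquad
T:=1+(M_\ell-M_{\ell_0})\Gamma_{\ell_0}.
\]
For $b\in\C^2$, consider $b_1G(\cdot,x;k)+b_2G(\cdot,x';k)$ on the graph with $|e|=\ell_0$. Replace it on $e$ by the solution on an edge of length $\ell$ with the same end values. The new function solves the equation on the graph with $|e|=\ell$, with sources $Tb$ at $x,x'$. Thus $\Gamma_\ell T=\Gamma_{\ell_0}$ for $\im k>0$.

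Let $k>k_0$, $k^2\notin\cZ$ and $\sin k\ell\,\sin k\ell_0\ne0$. If $T(k)$ is invertible, then $\Gamma_\ell$ has a finite boundary value at $k$. If $T(k)b=0$ with $b\ne0$, then $\Gamma_{\ell_0}(k)b\ne0$, and the function just constructed is an $L^2$ eigenfunction. The latter can happen only for countably many $k$. The singular part of $\mu_x=\mu_x^\ell$ is carried by the points where the boundary value is infinite. Therefore its singular continuous part on $(k_0^2,\infty)$ is carried by $\cZ$.

It remains to show that $\mu_x^\ell(\cZ)=0$ for almost every $\ell$. The Taylor coefficients of the function $p$ in Lemma \ref{lem:wegner} are bounded by $2$. For $0\le\psi\in C_c^\infty(0,\infty)$ and $\im k>0$, two integrations by parts give
\[
\Big|k\int\psi(\ell)\,G(x,x;k)\,d\ell\Big|\le\|\psi\|_{L^1}+2\sum_{n\ge1}\frac{\|\psi''\|_{L^1}}{|k|^2n^2}.
\]
So the measure $\int\psi(\ell)\mu_x^\ell\,d\ell$ is absolutely continuous on $(0,\infty)$, and it vanishes on $\cZ$.
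\end{proof}

Let $V(n)$ be the number of vertices within combinatorial distance $n$ of a fixed vertex.

\begin{corollary}\label{cor:growth}
Assume the conditions of Theorem \ref{th:main}(ii). If $V(n)=O(n^2)$, then almost surely the spectrum of $\bH_\alpha$ in $(k_0^2,\infty)$ is singular. If $V(n)=o(n^2)$, then it is pure point.
\end{corollary}

\begin{proof}
Neither condition depends on the centre, so take it to be an arbitrary vertex $x$. Let $b_m$ be the number of edges between the spheres of radii $m$ and $m+1$. Radial test functions in \eqref{eq:R} give $R(x,Q)\ge\sum_{m<n}1/b_m$ whenever $Q$ has no vertex at distance less than $n$ from $x$. Moreover,
\[
\sum_{n<m\le2n}\frac1{b_m}\ge\frac{n^2}{\Delta V(2n)}
\]
by the Cauchy--Schwarz inequality. In the first case this proves recurrence. In the second case $R(x,y)/\log n\to\infty$ uniformly for $y$ at distance $n\to\infty$, and Theorem \ref{th:main}(iii) applies.
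\end{proof}

\begin{example}\label{ex:Z2}
Let $\cG_d=\Z^2$ and let the lengths be exponentially distributed. Almost surely there are arbitrarily long edges, so $\sigma(\bH_0)=[0,\infty)$. By Theorem \ref{th:main}, this spectrum is purely singular, and $\EE|G(x,y;k)|^{1/8}$ decays at least like a power of $|x-y|$ for almost every $k>0$. \hfill$\lozenge$
\end{example}

\begin{example}\label{ex:wire}
Let $\cG_d=\Z\times(\Z/n\Z)^{d-1}$ with $n\ge3$ and $d\ge2$. Test functions depending only on the first coordinate give $R(x,y)\ge|x_1-y_1|/(2n^{d-1})$. Under the conditions of Theorem \ref{th:main}(ii),
\[
\EE\,|G(x,y;k)|^{1/8}\le C\exp\big(-c\,|x_1-y_1|/n^{d-1}\big),
\]
where $c$ and $C$ do not depend on $n$. \hfill$\lozenge$
\end{example}

\begin{remark}
Some restriction on vertices of degree two is necessary, because Kirchhoff conditions do not reflect there. A randomly subdivided line is recurrent and has purely absolutely continuous spectrum.
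\end{remark}

\section{Discrete Laplacians with Cauchy potentials}\label{sec:discrete}

Let $\cG_d$ be an infinite connected simple graph with degrees at most $\Delta$; degree two is now allowed. In $\ell^2(\cV)$ consider the Lloyd model
\[
(\rh f)(v)=\sum_{v'\sim v}\big(f(v)-f(v')\big)+\big(q(v)+\beta(v)\big)f(v).
\]
Here $q\colon\cV\to\R$ is arbitrary and nonrandom, and the $\beta(v)$ are independent Cauchy variables of width $\gamma>0$, that is, with density $\gamma/(\pi(\beta^2+\gamma^2))$.

\begin{theorem}\label{th:lloyd}
For every $\gamma>0$ there are $c,C>0$, depending only on $\Delta$ and $\gamma$, such that for almost every $E\in\R$
\[
\EE\,\big|(\rh-E-\I0)^{-1}(x,y)\big|^{1/8}\le C\,\E^{-cR(x,y)},\qquad x,y\in\cV.
\]
If $\cG_d$ is recurrent, then almost surely $\sigma_{\rm ac}(\rh)=\emptyset$. Under the summability condition of Theorem \ref{th:main}(iii), in particular if $V(n)=o(n^2)$, the spectrum of $\rh$ is almost surely pure point.
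\end{theorem}

\begin{proof}
Let $G^Q$ now be the kernel of $(\rh-\I1_Q-E-\I0)^{-1}$, and put $F_x^Q:=-1-2\I G^{Q\cup\{x\}}(x,x)$. We first prove \eqref{eq:escape} for this quantity.

(i) \emph{The network.} Take $X$ as in the proof of Theorem \ref{th:escape}, and put $\gamma':=\gamma/\Delta$. Widths of independent Cauchy variables add. So for each edge $e=\{v,v'\}$ meeting $X$ we may split off independent Cauchy summands $\beta_1,\beta_2$ of width $\gamma'$ from $\beta(v),\beta(v')$. Then
\[
\rh=\rh'+\sum_eM_e,\qquad M_e:=\begin{pmatrix}1+\beta_1&-1\\-1&1+\beta_2\end{pmatrix}\ \text{on}\ \ell^2(\{v,v'\}),
\]
where $\rh'$ is independent of the $M_e$. Let $\kappa$ be the boundary value at $z=E+\I0$ of the inverse of the compression of $(\rh'-\I1_Q-z)^{-1}$ to $X\cup\partial X$. It exists for almost every $E$ and is symmetric with $\im\kappa\le0$. It is the direct sum of a real diagonal matrix on $X$ and a block on $\partial X$.

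Insert a midpoint into each edge meeting $X$, attach a lead at $x$, and let all factors $w_e$ equal $1$. At the midpoint of $e$ use the block $(\I-M_e)^{-1}(\I+M_e)$, which expresses the relation $\I(\eta-\xi)=M_e(\xi+\eta)$. On the ports at $X\cup\partial X$ use the matrix $2\Pi^\top(\Pi\Pi^\top+\I\kappa)^{-1}\Pi-1$, where $\Pi$ is the vertex-port incidence matrix. It expresses the relations
\[
\xi+\eta=\Pi^\top f,\qquad \I\Pi(\eta-\xi)=\kappa f
\]
for a function $f$ on $X\cup\partial X$. On these ports $\|\xi\|^2-\|\eta\|^2=-\im(\kappa f,f)$. Hence this matrix is a symmetric contraction, lossless on $X$. For the input $a=1$, equations \eqref{eq:net} give
\[
\Big(\kappa+\sum_eM_e-\I1_{\{x\}}\Big)f=-2\I\delta_x,\qquad F=f(x)-1.
\]
The determinant of this system is a nonzero polynomial in the split-off variables, so it is almost surely nonzero. Thus $F=F_x^Q$.

(ii) \emph{The midpoints are noisy.} Write $\beta_i=-\I\gamma'(1+\zeta_i)/(1-\zeta_i)$. The block at a midpoint is $\bY(\zeta)=2\I(\I-M_e)^{-1}-1$. At $\zeta=0$ the matrix $M_e$ is normal with eigenvalues $-\I\gamma'$ and $2-\I\gamma'$, so $\|\bY(0)\|<1$. The coefficient of $\zeta_i$ in $t^\top\bY(1-B\bY)^{-1}t$ is $4\gamma's_i^\top s_i$, where $s_i$ is the $i$-th row of $s:=(\I-M_e)^{-1}(1-B\bY)^{-1}t$ at $\zeta=0$. Since $\|t\|_2\le2(3+\gamma')\|s\|_2$, Parseval's identity shows that $\bY(\zeta)$ is $\delta$-noisy with $\delta=\delta(\gamma')$.

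(iii) \emph{Conclusion.} Apply Lemma \ref{lem:slice} to the subdivided graph, whose resistance is $2R_X$. Let $\cN_j$ consist of all midpoints in $U_j$, and condition on the other midpoints. Visible vertices are at distance at most two, so $\Lambda(u_j)\le C(\Delta)/K$. For large $K$, Theorem \ref{th:iter} gives \eqref{eq:escape}.

The resolvent identity shows that \eqref{eq:rankone}, \eqref{eq:F} and the contractivity of \eqref{eq:Sigma} hold here with $k$ replaced by $1$. Also, $G^Q(x,x)$ is analytic in $\beta(x)$ in the lower half-plane, has nonnegative imaginary part, and has modulus at most $1/\gamma$ at $\beta(x)=-\I\gamma$. Hence $\EE|G^Q(x,x)|^{1/2}\le\sqrt{2/\gamma}$, which replaces \eqref{eq:apriori}. The proofs of Theorem \ref{th:main}(i) and (ii) use nothing else, and they give the first two assertions. Under the summability condition, almost surely $\sum_y|G^\emptyset(x,y)|^2<\infty$ for almost every $E$. The Simon--Wolff theorem \cite{sw} then gives pure point spectrum.
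\end{proof}

\begin{remark}
Recurrence cannot be omitted in Theorem \ref{th:lloyd}. On a regular tree of degree at least three, the Lloyd model has absolutely continuous spectrum for small $\gamma$ \cite{aw}.
\end{remark}

\appendix

\section{Green's functions and leads}\label{app}

\subsection{Self-adjointness and spectral measures}

Choose $\ell_*>0$ so that $|e|<\ell_*$ has probability less than $1/\Delta$. Edges shorter than $\ell_*$ do not percolate. Hence almost surely every infinite self-avoiding path has infinite length, and $\cG$ is complete. On a complete metric graph, the operator defined by \eqref{eq:bc} on compactly supported functions is essentially self-adjoint whenever it is bounded below (see \cite{kmn}, and \cite[Corollary 4.9]{ekmn} for $\alpha=0$). This remains true after finitely many edges are changed or removed and finitely many half-lines are added. In particular, every $L^2$ solution of $-f''=Ef$ satisfying \eqref{eq:bc} lies in the domain.

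For $\im k>0$, the function $G(\cdot,v;k)$ is the unique $L^2$ solution of $-f''=k^2f$ with a unit source at $v$. This means that \eqref{eq:bc} holds, except that $\alpha(v)f(v)-\sum_{e\in\cE_v}f_e'(v)=1$ at $v$. The kernel is symmetric. Its vertex values have finite nontangential limits at almost every $k>0$.

\begin{lemma}\label{lem:cyclic}
If none of the measures $\mu_x$, $x\in\cV$, has an absolutely continuous (singular continuous) part in an open interval, then neither has $\bH_\alpha$.
\end{lemma}

\begin{proof}
The functions $G(\cdot,x;k)$, $x\in\cV$, $\im k>0$, span a reducing subspace. The spectral measure of $G(\cdot,x;k)$ is $|E-k^2|^{-2}d\mu_x(E)$. If $f$ is orthogonal to this subspace, then $(\bH_\alpha-k^2)^{-1}f$ vanishes at all vertices. So $f$ has the same spectral measure as it has for the direct sum of the Dirichlet Laplacians on the edges, and this measure is pure point.
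\end{proof}

\subsection{Scattering matrices}

Attaching a half-line at $v$ replaces $\alpha(v)$ by $\alpha(v)-\I k$ in the equation for the Green's function. Therefore
\begin{equation}\label{eq:rankone}
G^Q(\cdot,v;k)=\big(1-\I kG^Q(v,v;k)\big)\,G^{Q\cup\{v\}}(\cdot,v;k).
\end{equation}
Let half-lines be attached at $v_1,\dots,v_n$, with repetitions allowed, and let $\widetilde G$ be the Green's function. For $\im k>0$ and $a\in\C^n$ there is a unique solution $f$ of the form $a_j\E^{-\I kt}+b_j\E^{\I kt}$ on the half-lines which is square integrable on the rest of the graph. There it equals $-2\I k\sum_ja_j\widetilde G(\cdot,v_j;k)$. Hence $b=\Sigma(k)a$ with
\begin{equation}\label{eq:Sigma}
\Sigma_{ij}(k)=-\delta_{ij}-2\I k\,\widetilde G(v_i,v_j;k).
\end{equation}
The matrix $\Sigma(k)$ is symmetric and analytic in $k$. It is a contraction, since integration by parts over the graph without the half-lines gives
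\[
\|a\|^2-\|b\|^2=\frac{\im k}{|k|^2}\Big(\|f'\|^2+|k|^2\|f\|^2+\sum_v\alpha(v)|f(v)|^2\Big).
\]
For a single vertex with $d$ half-lines, $\Sigma(k)$ is the matrix \eqref{eq:Sv}. By \eqref{eq:rankone} and \eqref{eq:Sigma},
\begin{equation}\label{eq:F}
F_x^Q(k)=-1-2\I kG^{Q\cup\{x\}}(x,x;k)=\frac{p-1}{p+1},\qquad p:=-\I kG^Q(x,x;k).
\end{equation}

\begin{lemma}\label{lem:glue}
Attach half-lines at $x$ and $Q$. Replace each edge of a finite set $\cE'$ by two half-lines, one at each end. Let $Y$ be the scattering matrix of the resulting graph, with the rows and columns of the half-lines first attached at $Q$ deleted. Put $w_e=\E^{\I k|e|}$ for $e\in\cE'$. Then $Y$ is a symmetric contraction independent of the lengths in $\cE'$, and
\[
F_x^Q(k)=\iota^\top Y(1-WY)^{-1}\iota,\qquad\im k>0.
\]
For almost every $k>0$, this identity holds almost surely for the boundary values.
\end{lemma}

\begin{proof}
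Write a solution on the half-edge $i$ as $\xi_i\E^{-\I kt}+\eta_i\E^{\I kt}$, where $t$ is the distance from the vertex. The expressions on the two halves $i,i'$ of $e$ agree exactly when $\xi_i=w_e\eta_{i'}$ and $\xi_{i'}=w_e\eta_i$. So the scattering problem is equivalent to \eqref{eq:net}, which is uniquely solvable since $\|W\|<1$.

The bounded analytic function $Y$ has boundary values almost everywhere. For fixed real $k$ and fixed $Y$, the determinant $\det(1-WY)$ is a polynomial in the $w_e$ with constant term $1$. The $w_e$ are independent and have densities, so it is almost surely nonzero. We may therefore pass to the limit.
\end{proof}

\end{document}
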